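\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator\Var{Var}
\DeclareMathOperator\Stab{Stab}
\DeclareMathOperator\rank{rank}
\let\al\alpha
\let\be\beta
\let\ga\gamma
\let\de\delta
\let\la\lambda
\let\si\sigma
\let\om\omega
\let\De\Delta
\let\bd\partial
\newcommand\tO{\tilde O}

\title{A linear bound on solutions of quadratic equations in free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a solvable quadratic equation in a free group has a solution in which the length of every variable is at most an absolute constant times the total length of the coefficients. A linear bound also holds for parametric solutions. Both bounds follow from a theorem on pairs of arc systems on a surface, which also proves Negami's conjecture on joint crossing numbers.
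\end{abstract}

\maketitle

\section{Introduction}

Let $F_A$ be the free group with basis $A$, and let $Q$ be a word in the letters of $A$, some variables, and their inverses. The word $Q$ and the equation $Q=1$ are {\em quadratic} if each variable of $Q$ occurs in it exactly twice. They are {\em orientable} if the two occurrences always have opposite exponents. Following \cite{LM}, we write $\Var(Q)$ for the set of variables, $n(Q)$ for their number and $c(Q)$ for the total length of the coefficients. A {\em solution} is a homomorphism $\al\colon F_{A\cup\Var(Q)}\to F_A$ which fixes $A$ and satisfies $Q^\al=1$. Homomorphisms of groups act on the right.

Solvability of quadratic equations is decidable \cite{CE} and NP-complete \cite{KLMT}. Their connection with surfaces was developed by Culler \cite{Culler} and Ol'shanskii \cite{Ol}. Lysenok and Myasnikov \cite{LM} proved that a solvable equation has a solution with $|x^\al|\le 40\,n(Q)c(Q)$ for all variables $x$ if $Q$ is orientable, and with $|x^\al|\le150\,n(Q)^2c(Q)$ otherwise. For the standard orientable form they obtained $8c(Q)$. Kharlampovich and Vdovina \cite{KV} obtained $2c(Q)$ and $12c(Q)^4$ for the standard orientable and non-orientable forms.

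Linear bounds for products of commutators and of squares have topological counterparts. These are the short canonical systems of loops of Lazarus, Pocchiola, Vegter and Verroust \cite{LPVV} and of Fuladi, Hubard and de Mesmay \cite{FHM}. However, the passage from a standard form to an arbitrary word costs a factor $n(Q)$, and to our knowledge no bound better than $O(n(Q)c(Q))$ was known for arbitrary $Q$. We remove the dependence on $n(Q)$ altogether.

\begin{theorem}\label{thm:main}
There is an absolute constant $N$ with the following property. Every quadratic equation $Q=1$, orientable or not, which is solvable in $F_A$ has a solution $\al$ such that for every variable $x$,
$$
 |x^\al|\le N\,c(Q).
$$
\end{theorem}

This is optimal up to the value of $N$: all solutions of $x^2=a^{2m}$ and of $x^{-1}ax=b^{-m}ab^m$ have length at least $m$.

Let $T$ be an infinite alphabet of parameters. A {\em parametric solution} is a homomorphism $\eta\colon F_{A\cup\Var(Q)}\to F_{A\cup T}$ which fixes $A$ and satisfies $Q^\eta=1$. Let $\Stab(Q)$ be the group of automorphisms of $F_{A\cup\Var(Q)}$ which fix $A$ and send $Q$ to a conjugate. As in \cite{LM}, we call $\eta$ a {\em generalization} of a parametric solution $\theta$ if $\theta=\phi\eta\om$ for some $\phi\in\Stab(Q)$ and some endomorphism $\om$ of $F_{A\cup T}$ fixing $A$. The next theorem removes the same factors $n(Q)$ and $n(Q)^2$ from \cite[Theorem 1.2]{LM}.

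\begin{theorem}\label{thm:param}
There is an absolute constant $N$ such that every parametric solution of a quadratic equation $Q=1$ has a generalization $\eta$ with $|x^\eta|\le N(c(Q)+n(Q))$ for every variable $x$.
\end{theorem}

Both theorems are deduced from a statement about surfaces.

\begin{theorem}\label{thm:arcs}
There is an absolute constant $C$ with the following property. Let $S$ be a compact connected surface with non-empty boundary. Let each of $\mathcal R$ and $\mathcal B$ be a finite family of disjoint simple proper arcs in $S$, the two families having no common endpoints. Let $w\colon\mathcal B\to[0,\infty)$ have total sum $W$. Then there is a homeomorphism $f$ of $S$, fixing $\bd S$ pointwise, such that
$$
 \sum_{y\in\mathcal B}w(y)\,|f(x)\cap y|\le CW\qquad\text{for every }x\in\mathcal R .
$$
\end{theorem}

Matou\v sek, Sedgwick, Tancer and Wagner \cite{MSTW} studied the total number of crossings for families of $m$ and $n$ curves. They proved the bound $O(mn)$ for planar $S$ and $O((m+n)^4)$ in general, and suspected that $O(mn)$ always holds. Negami \cite{Negami} bounded the number of crossings of two graphs on a closed surface of genus $g$ by $O(g|E(G_1)||E(G_2)|)$; see \cite{FHM} for a correction in the non-orientable case. He conjectured that the factor $g$ can be dropped. For related questions on shortest path embeddings, see \cite{HKMT,Univ}.

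\begin{corollary}[Negami's conjecture]\label{cor:negami}
For any graphs $G_1$ and $G_2$ embedded in a closed connected surface, there is a homeomorphism $f$ of the surface such that every edge of $f(G_1)$ crosses $G_2$ at most $C|E(G_2)|$ times.
\end{corollary}

Our constants are very large and we do not compute them. We also do not prove the stronger assertion, discussed in \cite{FHM}, that each individual pair of edges can be made to cross $O(1)$ times.

The proof of Theorem \ref{thm:arcs} builds $f$ from the boundary inwards, by the transformations of Section \ref{sec:transformations}. Each family is first arranged in subsurfaces, called windows, most of which have expanders as dual graphs. Small windows are eliminated in Section \ref{sec:small} by a Ramsey-type argument. In large windows, expansion supplies short auxiliary arcs (Section \ref{sec:expanders}), which let us bring chosen parts of the two boundaries together. In Section \ref{sec:large} we show that each auxiliary arc then pays for the elimination of polynomially many arcs. The genus left over is absorbed by handles set aside at the start. Section \ref{sec:solutions} returns to equations.

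Several tools are borrowed. The orienting curve comes from \cite{MSTW,FHM}, and Lemma \ref{lm:row} is the handle-by-handle reduction of \cite{LPVV,LM}. We use elementary forms of expander decomposition \cite{KVV}, random sparsification \cite{Karger}, expander pruning \cite{SW} and multiplicative weights \cite{AHK}. The count in Lemma \ref{lm:dense} is modelled on the theory of Davenport--Schinzel sequences \cite{SA}. We prove the versions that we need.

\section{Arc systems and ribbon graphs}\label{sec:systems}

Surfaces are compact and connected and have non-empty boundary. Arcs are simple and properly embedded. Implied constants are absolute.

A {\em system} is a surface with a finite family of disjoint arcs. The endpoints of the arcs are its {\em ends}, and the pieces obtained by cutting along all the arcs are its {\em faces}. The {\em dual graph} has a vertex for each face and an edge for each arc. The system is {\em filling} if all faces are discs. In the rest of this section surfaces are oriented, so the dual graph of a filling system is a ribbon graph whose surface is the given one.

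The genus $\ga(H)$ of a ribbon graph $H$ is the sum of the genera of its components. Deleting an edge lowers it by at most $1$. Deleting an edge which lies on two different boundary circles changes neither the genus nor the components. Hence $H$ has a spanning subgraph of the same genus, with the same components, in which each component has one boundary circle. If $H$ is a simple graph with $v$ vertices and $e$ edges, then Euler's formula gives
\begin{equation}\label{eq:euler}
 2\ga(H)\ge e/3-v .
\end{equation}

Two arcs are {\em linked} if their ends alternate on a boundary circle. Cutting along linked arcs $a$ and $b$ changes this circle as follows:
\begin{equation}\label{eq:cut}
 U_0\,a\,U_1\,b\,U_2\,a\,U_3\,b\,U_4\ \longrightarrow\ U_0U_3U_2U_1U_4 .
\end{equation}
Thus it reverses the cyclic order of the four {\em gaps} between their ends.

The {\em rank} of a family of arcs with ends on one circle is the rank over $\mathbb F_2$ of the matrix recording which pairs are linked. The family is {\em nonsingular} if this matrix is. The matrix is the intersection form of the union of a collar and bands along the arcs, so the rank is twice the genus of this union. We use the following standard consequences.

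\begin{itemize}
\item Omitting an arc lowers the rank by at most $2$. Cutting along a linked pair of the family lowers it by exactly $2$.
\item For even $k$, a family of rank at least $k$ has a nonsingular subfamily of $k$ arcs.
\item On a surface of genus $\ga$ with one boundary circle, $n$ arcs with connected complement have rank at least $2n-2\ga$. A filling system has rank $2\ga$, and an arc of it is non-separating if and only if it is linked with another one.
\end{itemize}

Consider $r$ disjoint intervals of the circle, called {\em blocks}. Regarding them as vertices, and the arcs of a family with both ends in them as edges, we get a ribbon graph $H$. We call $\ga(H)$ the {\em genus of the set of blocks}. The collar is obtained from the vertices by adding $r$ bands, so the rank of these arcs satisfies
\begin{equation}\label{eq:blocks}
 2\ga(H)\le\rank\le2\ga(H)+2r .
\end{equation}

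\begin{lemma}\label{lm:dense}
Let $s\ge2$ be an integer and $\tau\ge1$. Suppose that a family of arcs has its ends in $m$ blocks, at most $s^{100}$ in each, and that $\pi$ pairs of distinct blocks are joined by arcs. If every set of $r\le s+1$ blocks has genus at most $\tau r$, then the family has rank $O(\tau^{100}(m+\pi))$.
\end{lemma}

\begin{proof}
Call an arc a {\em loop} if both its ends lie in one block. Two other arcs are in the same {\em class} if they join the same blocks. For a block $v$, list in order the ends of non-loops in $v$, and write for each of them the block containing the opposite end. This gives a word $w_v$. A {\em run} of a word is a maximal subword of equal letters.

Write the linking matrix as $L_1+L_2$, where $L_2$ consists of the entries between non-loops of different classes. A loop can only be linked with arcs having an end in its block. So $L_1$ is a sum of $O(m+\pi)$ linking matrices of single blocks and pairs of blocks, and it has rank $O(\tau(m+\pi))$ by \eqref{eq:blocks}.

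To an end of a non-loop assign the vector which records, for each non-loop of another class, the parity of the number of its ends preceding the given end. This vector is constant along a run, and each non-zero row of $L_2$ is a sum of two such vectors. So the rank of $L_2$ is at most the total number of runs. It remains to show that if $w_v$ has $D$ different letters, then it has at most $(11\tau)^{100}D$ runs.

Delete from $w_v$ all but $r$ of its different letters, where $1\le r\le s$. We claim that at most $10\tau r$ runs remain. The corresponding arcs form a connected bipartite ribbon graph with $r+1$ vertices and genus at most $2\tau r$. A boundary circle with $j$ corners at $v$ contributes $j-1$ to the difference between the numbers of edges and of boundary circles. Each change of letter is a corner on a circle with $j\ge2$. By Euler's formula there are at most $8\tau r+2r-2$ changes, which proves the claim.

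Now contract each run of $w_v$ to one letter. Take a subword with $d$ different letters and divide it into $s$ consecutive parts. We claim that there are at most $11\tau d$ pairs (part, letter occurring in it). If $d\le s$, the subword has length at most $10\tau d$. If $d>s$, take the $s$ letters which occur in the most parts. They account for at most $10\tau s+s$ pairs, and the claim follows by averaging. After $100$ rounds of division into nearly equal parts, all parts have length at most $1$. This gives the required bound.
\end{proof}

A {\em window} of a system is a subsurface with one boundary circle, cut off by an arc disjoint from the system. We also use this word for the corresponding interval of the boundary. Arcs inside a window are not linked with arcs outside it.

\section{Transforming pairs of systems}\label{sec:transformations}

A {\em pair} consists of a {\em red} system on a surface $S$, a weighted {\em blue} system on a surface $S'$, and an identification of $\bd S$ with $\bd S'$ which extends to a homeomorphism. Red and blue ends are distinct. An extension which makes red and blue arcs transverse is a {\em realization}. We have to find a realization in which every red arc crosses blue arcs of total weight $O(W)$.

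We may add arcs to either system, giving added blue arcs weight $0$. For oriented surfaces the identification is required to preserve orientation, and it then extends if and only if the genera agree. We use five transformations of oriented pairs. In each case a realization of the new pair gives one of the old pair.

(T1) {\em Sliding.} Change the identification by an isotopy. Performing the isotopy in a collar, we get one extra crossing each time a red end passes a blue end. Any two arrangements of ends on a circle are joined by a slide in which two ends pass each other at most twice. On an interval they pass at most once, and only if their order changes.

(T2) {\em Cutting.} Cut $S$ and $S'$ along non-separating arcs with the same endpoints, transverse to the systems, and identify the new sides. Crossed arcs are divided into {\em pieces}, which inherit their weights and have {\em new ends}. No crossings arise.

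(T3) {\em Matching.} Slide the ends of a non-separating red arc onto those of a non-separating blue arc, and cut along the two arcs. They disappear from the systems. In the old pair we draw them side by side, with at most one crossing.

(T4) {\em Slitting.} Remove from one surface a thin neighbourhood of a tree meeting the boundary in a single leaf. Remove from the other a small empty half-disc at the same point. No crossings arise.

(T5) {\em Erasing.} Delete an arc which cuts off a disc along an interval with no other ends of either colour. No crossings arise.

In a pair of discs all arcs can be drawn as straight chords. So it is enough to reach a pair of discs under the following condition.
\begin{equation}\label{eq:goal}
\parbox{0.8\textwidth}{Every arc is divided into $O(1)$ pieces, and every red end, original or new, passes blue ends of total weight $O(W)$, counted with multiplicity.}
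\end{equation}
A sequence of transformations is {\em cheap} if each red end passes each blue end $O(1)$ times.

Suppose that an interval contains all the ends of a linked red pair and of a linked blue pair. We can slide inside the interval so that the four red ends meet the four blue ones, and match both pairs. We call this a {\em plain step}. It is cheap, and by \eqref{eq:cut} it only permutes parts of the interval.

\begin{proposition}\label{prop:reduction}
It suffices to prove Theorem \ref{thm:arcs} for pairs of oriented surfaces of large genus $g$ with one boundary circle, each cut by its system into $4g-2$ hexagons.
\end{proposition}

\begin{proof}
{\em Step\/} 1: Orienting the surfaces.

Let $S$ be non-orientable, and orient its boundary circles. Add arcs so that the red system is filling and its dual graph has degrees at most $3$. The obstruction to extending the orientation of $\bd S$ is a non-zero class in $H^1(S,\bd S;\mathbb F_2)\cong H_1(S;\mathbb F_2)$. Represent it by disjoint simple cycles of the dual graph, and add a minimal set of edges connecting them. These edges form disjoint trees attached to the cycles at leaves. Adding the boundaries of thin neighbourhoods of the trees, we join the cycles into one simple closed curve $\kappa$ in the same class. It crosses each arc at most twice.

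The complement of $\kappa$ has an orientation which induces the given one on $\bd S$ and changes across $\kappa$. It is connected, since $S$ is non-orientable. The Euler characteristic and the number of boundary circles of $S$ determine whether $\kappa$ is one-sided. Construct a blue curve $\kappa'$ in the same way. Identify neighbourhoods of $\kappa$ and $\kappa'$, respecting the orientations of the complements of the curves. Cutting along the curves gives an oriented pair, any realization of which glues to a realization of the original one.

{\em Step\/} 2: Joining the boundary circles.

Let the circles be $\bd_0,\dots,\bd_b$. Choose a tree in $S$ which meets each circle in one leaf and crosses each arc at most once. Slit along all of it except short terminal segments at $\bd_1,\dots,\bd_b$. Add these segments to the system as arcs $x_1,\dots,x_b$. In the same way obtain blue arcs $y_i$ joining $\bd_0$ to $\bd_i$.

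Fix a base point on $\bd_0$, and number the circles in the order of the ends of the $x_i$. For $i=1,\dots,b$, place the red ends preceding $x_i$ on $\bd_0$ before all blue ends, and those following $x_i$ after all blue ends. Then match $x_i$ with $y_i$. Each red end is moved $O(1)$ times, so this is cheap.

{\em Step\/} 3: Normalizing the systems.

There is now one boundary circle, and any change of the identification is cheap. So we may ignore arcs which cut off discs, and keep one arc from each class of parallel arcs, adding up the weights. The omitted arcs are later drawn as tiny arcs at the boundary or close to their representatives. For $g\ge1$, extend both systems to maximal ones, whose faces are $4g-2$ hexagons. If $g$ is bounded, then $g$ plain steps finish the proof.
\end{proof}

\begin{lemma}\label{lm:windows}
Let a filling system have one boundary circle. Let $\Sigma_1,\dots,\Sigma_r$ be disjoint subsurfaces of the interior, each with one boundary circle, whose union meets each arc in at most three segments. Then one slitting turns the $\Sigma_i$ into disjoint windows. It divides each arc into $O(1)$ pieces and leaves the system filling.
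\end{lemma}

\begin{proof}
The complement of the $\Sigma_i$ is connected. Choose a tree in it which meets $\bd S$ and each $\bd\Sigma_i$ in one leaf, and which crosses each of the remaining segments of arcs at most once. Add to this tree each circle $\bd\Sigma_i$ with a small gap removed, and slit along the result.
\end{proof}

\section{An elimination process for small windows}\label{sec:small}

In this section the boundary is one circle with a base point.

\begin{definition}
A {\em row} of length $t$ consists of $t$ linked pairs lying in $t$ disjoint intervals which avoid the base point.

A {\em ladder} of length $t$ consists of linked pairs $(a_i,b_i)$, $1\le i\le t$, and two chains of non-empty intervals $P_0\supseteq\dots\supseteq P_t$ and $P_0'\supseteq\dots\supseteq P'_t$, with $P_0\cap P_0'=\varnothing$, satisfying two conditions.
\begin{enumerate}
\item[(i)] The ends of $a_i$ and $b_i$ lie in $(P_{i-1}\setminus P_i)\cup(P'_{i-1}\setminus P'_i)$. The ends of $b_i$ separate $P_i$ from $P_i'$.
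\item[(ii)] Each of the two sides of each chain is either {\em fixed}, meaning that the intervals never shrink on that side, or {\em active}, meaning that for every $i$ the part removed on that side contains an end of $a_i$ or $b_i$. At least one of the four sides is fixed.
\end{enumerate}
\end{definition}

We use two classical facts. A sequence of more than $ab$ distinct numbers has an increasing subsequence of length $a+1$ or a decreasing one of length $b+1$ \cite{ES}. A finite family of intervals of a line with no $t$ disjoint members can be pierced by $t-1$ points.

\begin{lemma}\label{lm:ramsey}
A family of rank at least $32t^5$ contains a row or a ladder of length $t$.
\end{lemma}

\begin{proof}
Pass to a nonsingular subfamily of $n=32t^5$ arcs, and put $q=2t(t^2+1)$. Open the circle at the base point, so that each arc spans an interval.

Suppose that no point is spanned by more than $2tq$ arcs. A maximal set of disjoint linked pairs has at least $n/4$ pairs, since at most $n/2$ arcs are pairwise unlinked. Each point is spanned by at most $2tq$ of these pairs, and $n/4\ge2t^2q$. So $t$ of the pairs form a row.

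Otherwise some point is spanned by more than $2tq$ arcs. Among them there are $2t+1$ pairwise linked arcs or $q+1$ nested ones.

{\em Case\/} 1: The arcs $c_1,\dots,c_{2t+1}$, listed by their first ends, are pairwise linked. Take the pairs $(c_{2i-1},c_{2i})$. Let $P_i$ and $P_i'$ be spanned by the first and by the second ends of $c_{2i+1},\dots,c_{2t+1}$. This is a ladder with both right sides fixed.

{\em Case\/} 2: The arcs $c_1,\dots,c_{q+1}$ are nested. They divide the circle into layers $L_0,\dots,L_{q+1}$, where $L_j$ lies between $c_j$ and $c_{j+1}$ for $1\le j\le q$. For these $j$, nonsingularity gives an arc $d_j$ linked with just one of $c_j,c_{j+1}$. It has one end in $L_j$ and a {\em far} end in some $L_{f(j)}$ with $f(j)\ne j$.

The notion of a ladder does not involve the base point. So after reversing the numbering if necessary, we have $f(j)<j$ for at least $q/2$ indices. Consider only these. For them $d_j$ is linked with $c_j$. Let $D_j$ be the closed interval bounded by the ends of $c_j$ and containing $L_{q+1}$. We will choose $j_1<\dots<j_t$ and take $(a_i,b_i)=(d_{j_i},c_{j_i})$ and $P_i=D_{j_i+1}$ for $i\ge1$.

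If $t$ of the intervals $[f(j),j]$ are disjoint, choose their indices. Let every $P_i'$ be one and the same point of $L_0$, and let $P_0$ be its complement.

Otherwise there is an integer $z$ with $f(j)\le z<j$ for more than $t^2$ indices. Put $P_0=D_{z+1}$ and let $P_0'$ be its complement. The far ends of these $d_j$ lie in $P'_0$. Choose $t$ indices for which they are monotone along $P'_0$, and let $P_i'$ be the part of $P_0'$ beyond the far end of $d_{j_i}$. In both situations we obtain a ladder.
\end{proof}

The next two statements also hold with the colours interchanged.

\begin{lemma}\label{lm:row}
Suppose that all blue ends lie in an interval $Z$ avoiding the base point, and that the blue system has a row. Then the pairs of the row can be matched one after another with arbitrarily chosen linked red pairs in $Z$, by a cheap sequence of transformations inside $Z$.
\end{lemma}

\begin{proof}
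Go through the row from left to right. Keep the blue ends preceding the current interval of the row at the left extremity of $Z$, and those following it at the right extremity. Make a plain step, moving only the blue ends in the current interval. Each blue end is moved $O(1)$ times.
\end{proof}

\begin{proposition}\label{prop:small}
Let $Z$ be a filling red window of genus $t$ which avoids the base point and contains all blue ends. Let $\mathcal C$ be a family of blue arcs of rank at least $32t^5$. Then a cheap sequence of slides, erasures of red arcs and matchings with linked pairs from $\mathcal C$, all inside $Z$, reduces $Z$ to genus $0$.
\end{proposition}

\begin{proof}
By Lemmas \ref{lm:ramsey} and \ref{lm:row} we may assume that $\mathcal C$ contains a ladder of length $t$. At step $i$ we cut along $b_i$ and $a_i$. The earlier steps leave $P_{i-1}$ and $P'_{i-1}$ intact, so these arcs are still linked. At step $i$, give a point of the blue circle {\em type} $1$ if it lies in the gap containing $P_i$, type $2$ if it lies in the gap containing $P_i'$, and type $0$ otherwise.

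Consider the two stretches of the circle between $P_{i-1}$ and $P'_{i-1}$. A stretch adjacent to a fixed side lies in the same gap as that interval, and stays adjacent to that side for good. A stretch between two active sides lies in a gap of type $0$. By \eqref{eq:cut} it is carried into the other stretch, which is adjacent to a fixed side. So a point which leaves the two chains at step $i$ has constant non-zero type from step $i+2$ on. Thus each point changes its type $O(1)$ times and has type $0$ at $O(1)$ steps.

This applies to the base point. When it has type $0$, we make a plain step. The other steps form $O(1)$ series in which its type is constant. It suffices to treat one series, say of type $2$.

We keep the blue ends of type $2$ at the two extremities of $Z$, according to whether they precede or follow $P_i$. We keep those of type $1$ at a {\em mark} between two consecutive red ends. Before each step, erase all red arcs of $Z$ which cut off discs, innermost first, after sliding the blue ends out of them. Then every separating red arc of $Z$ encloses a non-separating one.

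Suppose that no non-separating arc encloses the mark. Take the smallest separating arc enclosing it, or all of $Z$ if there is none. Inside it, move the mark until it first passes an end of a non-separating arc. On the way the mark enters separating arcs but never leaves one.

Now a non-separating red arc $x$ encloses the mark. Since $b_i$ encloses the gap of type $1$, we can match $b_i$ with $x$, moving only the ends of $a_i,b_i$ and the ends of type $0$. There are now two circles. One contains the mark and the other the base point. Since the window is connected and filling, some red arc of it joins the two circles. We match this arc with $a_i$, again moving only the ends of $a_i$ and the ends of type $0$.

Separating arcs remain separating, and cutting keeps the mark on the same side of them. So the mark passes each red end at most once in the series. All other moves of a blue end happen when it changes type, has type $0$, or is matched. Each erased arc is erased only once. Hence the sequence is cheap.
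\end{proof}

\section{Expanders and auxiliary arcs}\label{sec:expanders}

From now on $g$ is large and $\la=\log g$. The notation $\tO$ hides fixed powers of $\la$.

A graph with $V$ vertices is a {\em $\be$-expander} if at least $\be|Y|$ edges leave every set $Y$ of at most $V/2$ vertices. We consider only {\em subcubic} graphs, whose degrees are at most $3$, and $\be\le1$. In such an expander a ball grows by a factor $1+\be/3$ until it contains more than half of the vertices. So the diameter is $O(\be^{-1}\log V)$.

\begin{lemma}\label{lm:decomposition}
A ribbon graph $H$ with $V$ vertices has a spanning subgraph of genus at least $\ga(H)-\be V\log_2V$ whose components are $\be$-expanders with one boundary circle each.
\end{lemma}

\begin{proof}
Repeat two operations while possible. First, delete an edge lying on two boundary circles; this preserves the genus. Second, if a set $Y$ violates expansion in its component, delete the edges leaving $Y$ and charge $\be$ to each vertex of $Y$. A vertex is charged only when its component is at least halved.
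\end{proof}

\begin{proposition}\label{prop:structure}
After one slitting, which divides each arc into $O(1)$ pieces, a system as in Proposition \ref{prop:reduction} is filling and has disjoint windows of two kinds:
\begin{enumerate}
\item[(i)] $h=\lfloor g\la^{-3}\rfloor$ {\em reserve} windows of genus $1$;
\item[(ii)] {\em main} windows, whose dual graphs are subcubic $\la^{-6}$-expanders with $O(g)$ vertices in all.
\end{enumerate}
These windows contain all but $O(g\la^{-5})$ of the genus.
\end{proposition}

\begin{proof}
Consider a subgraph of the dual graph of genus at least $g/2$. By Lemma \ref{lm:decomposition} with $\be=1/(100\la)$, it contains a connected graph of positive genus and diameter $O(\la^2)$. Take a breadth-first spanning tree of the latter. Some two of the fundamental cycles have intersection number $1$ modulo $2$. Their union has genus $1$, one boundary circle, no leaves and $O(\la^2)$ vertices. Deleting these vertices lowers the genus by $O(\la^2)$. So we can choose $h$ disjoint subgraphs of this kind.

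Remove thin neighbourhoods of them from the surface. What remains has genus $g-h$. The segments of arcs fill it, with a subcubic dual graph on $O(g)$ vertices. Apply Lemma \ref{lm:decomposition} to this graph with $\be=\la^{-6}$, and take thin neighbourhoods of the components. Now apply Lemma \ref{lm:windows} to all the neighbourhoods.
\end{proof}

The letter $V$ will denote the initial number of faces of a main window. The window is {\em small} if $V\le g^{1/6}$ and {\em large} otherwise. Put $\psi=\la^{-27}$.

\begin{lemma}\label{lm:frame}
The dual graph of a large window has a spanning subgraph $K$ which is a $\psi$-expander and has at most $V-1+3V\la^{-5}$ edges.
\end{lemma}

\begin{proof}
Put $\si=\la^{13}$. Divide a spanning tree into subtrees, called clusters, with between $\si$ and $4\si$ vertices each. This is possible because the tree is subcubic. Form $K$ by adding each other edge to the tree independently with probability $\la^{-5}$. With probability at least $1/2$, at most $3V\la^{-5}$ edges are added.

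A union of $j$ clusters, where $j$ is at most half their number, has at least $j\la^7$ outgoing edges in the dual graph. By Chernoff's bound, fewer than $j$ of them lie in $K$ with probability at most $e^{-j\la^2/8}$. There are at most $V^j$ such unions. So we can choose $K$ for which this never happens.

Let $|Y|\le V/2$, and let $b$ edges of $K$ leave $Y$. Then $Y$ splits at most $b$ clusters. The union $Y'$ of the clusters contained in $Y$ therefore satisfies $|Y\setminus Y'|\le4\si b$, and at most $13\si b$ edges of $K$ leave it. So $Y'$ or its complement consists of at most $13\si b$ clusters. In either case $|Y'|\le52\si^2b$, and hence $|Y|\le56\si^2b$.
\end{proof}

We call $K$ the {\em frame} of the window. The frame of a small window is any spanning tree. Arcs which are not edges of the frame are {\em free}. A main window of genus $\ga$ has at least $2\ga-3V\la^{-5}$ free arcs, and their complement is connected. So their rank is at least $2\ga-6V\la^{-5}$. This remains true after linked pairs of free arcs are matched.

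\begin{lemma}\label{lm:pruning}
Suppose that vertices of a subcubic $\be$-expander with $V$ vertices are deleted one at a time, at most $\be V/100$ in all. After each deletion we can remove further vertices so that the remaining graph is a $\be/8$-expander, and so that at most $15u/\be$ vertices are missing after $u$ deletions.
\end{lemma}

\begin{proof}
Whenever a set violates $\be/8$-expansion in the remaining graph, remove it. If $Y$ is the set of missing vertices, then at most $3u+\be|Y|/8$ edges leave $Y$. As long as $|Y|\le3V/4$, at least $\be|Y|/3$ edges leave it, and so $|Y|\le15u/\be\le0.15V$. One further removal cannot then take $|Y|$ above $3V/4$.
\end{proof}

\begin{lemma}\label{lm:routing}
In a filling system on an oriented surface, let a set $Y$ of faces span a connected subgraph of the dual graph with positive genus and diameter at most $L$, where $L\ge1$.
\begin{enumerate}
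\item[(i)] Any two boundary points on faces in $Y$ are joined by a non-separating arc.
\item[(ii)] Any four points in one boundary side of a face in $Y$ are the ends of two disjoint linked arcs.
\end{enumerate}
In both cases the arcs meet $O(L)$ faces, all in $Y$, and together cross each arc of the system at most four times.
\end{lemma}

\begin{proof}
Glue the faces in $Y$ along a breadth-first spanning tree to get a disc $D$. Since the genus is positive, there are two other edges $e,e'$ whose sides alternate on $\bd D$. For (ii), join the four points to these four sides by disjoint chords of $D$.

For (i), let $\al_0$ be the chord of $D$ between the two points. Let $\al_1$ consist of two disjoint chords from these points to the two sides of $e$; one of the two pairings permits this. Modulo $2$, the sum $\al_0+\al_1$ is homologous to the fundamental cycle of $e$. This cycle has intersection number $1$ with that of $e'$. So $\al_0$ and $\al_1$ cannot both be separating. In both cases we draw each chord along a path of the tree.
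\end{proof}

\section{An elimination process for large windows}\label{sec:large}

A large window is {\em exhausted} if its genus is at most $V\la^{-4}$. We work on one red and one blue large window at a time, in {\em rounds} which are described below. A window may meet several partners in succession. Before its first round it has been changed only by matching linked pairs of free arcs.

We assume that all blue weights are positive, which can be arranged while at most doubling $W$. Let $W'$ be the total weight of the arcs of the blue window before its first round.

\begin{proposition}\label{prop:large}
Suppose that a red and a blue large window, neither of them exhausted, occupy the same interval of the boundary. Then a sequence of rounds inside this interval exhausts one of them, while each red end passes blue ends of total weight $O(W')$. Over all rounds with all partners, each arc is divided into at most five pieces.
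\end{proposition}

\begin{proof}
At the start of a round, let $k$ be the largest even number not exceeding the genus of either window. Then $g^{1/7}\le k\le V$ for both windows. Put $\tau=k^{0.0001}$. The round will make some number $M$ of matchings (T3) and $j$ cuts (T2), where
\begin{equation}\label{eq:round}
 \tau\le M=O(k^{0.32}),\qquad j=O(M/\tau),\qquad j=O(k^{0.29}).
\end{equation}
The boundary may split during the round, but it will be one circle again at the end.

{\em Step\/} 1: Cores and live arcs.

In each window we maintain a set of faces, the {\em core}. All cuts are made along {\em auxiliary} arcs, given by Lemma \ref{lm:routing} for the core. The faces they meet become {\em used}. Before the first round of a blue window we also declare used the faces adjacent to arcs of weight more than $W'V^{-0.9}$. There are at most $2V^{0.9}$ such faces.

Between rounds, the core is what remains when Lemma \ref{lm:pruning} is applied to the frame and to all faces used so far. During a round, it is what remains when a fresh application of that lemma is made to the core at the start of the round and to the faces used in this round. An unmatched free arc and its ends are {\em live} if both its faces have always been in the core. Otherwise the arc is {\em dead}.

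By induction on the operations, the core spans an expander in the frame with diameter $\tO(1)$, and each auxiliary arc uses $\tO(1)$ faces. By \eqref{eq:round}, a window undergoes $O(Vg^{-1/70000})$ cuts in all. So both applications of Lemma \ref{lm:pruning} are legitimate. The numbers of faces which ever leave the core, of dead arcs, and of pieces of crossed arcs are $o(V\la^{-5})$. We draw three conclusions.

\begin{enumerate}
\item[(a)] The window has genus at least $V\la^{-4}/2$ throughout a round. So the core spans a subgraph of positive genus in the dual graph, and Lemma \ref{lm:routing} applies. A boundary point next to a live end lies on a face of the core.
\item[(b)] Each arc is crossed in at most one application of Lemma \ref{lm:routing}, and so has at most five pieces. During a round, $\tO(j)$ arcs die and $\tO(j)$ new ends appear. New ends are not live, and a new blue end has weight at most $W'k^{-0.9}$.
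\item[(c)] The live arcs have connected complement, since the frame connects the core. At the start of a round, a window of genus $\ga$ has at least $2\ga-O(V\la^{-5})$ live arcs. So their rank is at least $\ga$, which is at least $k$.
\end{enumerate}

{\em Step\/} 2: Three operations.

At the start of each round the common interval reads
$$
 B^-\ R\ B\ R^+ .
$$
Here $R$ and $R^+$ contain only red ends, $B^-$ and $B$ only blue ends, and $B^-$ and $R^+$ contain no live ends. When the two windows first meet, we arrange this cheaply with $B^-$ and $R^+$ empty. The point between $R$ and $B$ is the {\em junction}.

{\em Cleaning.} Slide the red ends following the last live end of $R$ across $B$ into $R^+$. Slide the blue ends preceding the first live end of $B$ across $R$ into $B^-$. Afterwards the junction is next to live ends of both colours. Moreover, all of $R$ lies in one boundary side of a blue core face, and symmetrically for $B$.

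{\em Joining.} If two points are each next to live ends of both colours, cut along a red and a blue auxiliary arc between them.

{\em Fetching.} Let $I$ be an interval of $R$ with many live ends, and let there be many live ends to the right of it. Here ``many'' means more than can die in a round. We move the live ends of $I$ to the junction as follows.

Clean. Choose a red auxiliary arc from a point $p_1$ just before the first live end of $I$ to a point $p_3$ just after its last live end. Update the core. In the surface cut along this arc, choose a second auxiliary arc from a point $p_2$ just after the last live end of $I$ to a point $p_4$ just after the last live end of $R$. The two red arcs are linked. By Lemma \ref{lm:routing}(ii) there are two blue auxiliary arcs with the same ends. Cut along both pairs. Slide the new blue ends into $B^-$, and clean.

By \eqref{eq:cut}, the surviving live ends of $I$ are now the last live ends of $R$, and the order of live ends is otherwise unchanged. If several intervals are fetched in succession, then the stretch from the first fetched live end to the junction contains only ends from these intervals and new ends. Intervals of $B$ are fetched symmetrically.

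Every slide in a cleaning or a fetching moves an end into $B^-$ or $R^+$, where it stays while the two windows are together. So all these slides together are cheap. We call the other slides {\em working} slides.

{\em Step\/} 3: Choosing blocks.

For a red end $e$, let $W'\ell(e)$ be the total weight of the blue ends it has passed in working slides since the two windows met. Put
$$
 \mu=g^{1/20},\qquad u(e)=\exp(\mu\ell(e)),\qquad \Phi=\sum_e u(e).
$$
The sum is over all present and former ends of the red window. Let $\ell'(e)$ be the increase of $\ell(e)$ in the round. With $u$ and $\Phi$ taken at the start of the round, and $u=1$ for new ends, we will ensure that
\begin{equation}\label{eq:load}
 \ell'(e)\le k^{-0.4},\qquad \sum_eu(e)\ell'(e)=O(Mk^{-1.02}\Phi).
\end{equation}
Put
$$
 s=\lceil k^{0.01}\rceil,\quad \rho=\lceil k^{0.03}\rceil,\quad \de=\lceil k^{0.42}\rceil,\quad
 \De_0=\rho\de,\quad \De_1=\lceil k^{0.51}\rceil .
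$$
By (c) we can choose in each window a nonsingular family of $k$ live arcs. Call these arcs and their ends {\em marked}. For $\De\in\{\De_0,\De_1\}$, divide $R$ into blocks with $\De$ marked ends each, leaving next to the junction an unused remainder with between $\De$ and $2\De$ marked ends. Do the same for $B$. By (b) and \eqref{eq:round}, any blocks can be fetched one after another.

A red block is {\em light} if the sum of $u(e)$ over all its ends is at most $50\Phi\De/k$. A blue block is {\em light} if all its ends weigh at most $500W'\De/k$ together. For each colour, the other blocks contain at most $k/50$ marked ends. So the marked arcs with both ends in light blocks have rank at least $0.9k$.

The new blue ends of the round weigh $\tO(k^{-0.61})W'$ together. Since $\Phi\ge2k$, the new red ends have total potential $\tO(k^{-0.71})\Phi$. Both amounts are less than the allowance for one light block.

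For each colour and each $\De$, one of the following holds for the marked arcs.
\begin{enumerate}
\item[(D)] Some set of at most $2s$ light blocks has genus more than $\tau s$.
\item[(S)] $\Omega(k^{0.99})$ pairs of distinct light blocks are joined by arcs.
\end{enumerate}
Indeed, keep removing sets of $r\le s+1$ light blocks of genus more than $\tau r$. If we remove at least $s$ blocks, we stop and get (D). Otherwise the remaining light blocks carry rank at least $k/2$, and Lemma \ref{lm:dense} gives (S). For $\De=\De_1$ there are only $O(k^{0.98})$ pairs of blocks, so (D) holds.

{\em Step\/} 4: The round.

{\em Case\/} 1: For one colour, (D) holds with $\De_0$.

Use (D) with $\De_1$ for the other colour, and fetch both sets of blocks. This takes $O(s)$ cuts and kills $\tO(s)$ arcs. By \eqref{eq:blocks}, the live arcs of each colour in the fetched stretch have rank at least $\tau s$. Make $\lceil\tau s/4\rceil$ plain steps with live arcs inside the union of the two stretches. Then separate the colours again.

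Thus $M=2\lceil\tau s/4\rceil$, and \eqref{eq:round} holds. Let $\De_r$ and $\De_b$ be the sizes of the red and blue blocks. The red ends involved have total potential $O(s\De_r\Phi/k)$, and for each of them $\ell'=O(Ms\De_b/k)$. Since $s^2\De_0\De_1/k^2=O(k^{-1.02})$, we get \eqref{eq:load}.

{\em Case\/} 2: For both colours, (S) holds with $\De_0$.

Each colour has at most $m=2k/\De_0$ blocks. Divide each block into $\rho$ {\em cells} with $\de$ marked ends each, numbered in order by $\mathbb Z/\rho$. For each joined pair of distinct light blocks, retain one marked arc joining them.

Define a graph $\Pi$ with vertices $(I,J,d)$, where $I$ is a light red block, $J$ a light blue block and $d\in\mathbb Z/\rho$. Take a retained red arc from cell $a$ of $I$ to cell $a'$ of $I'$, and a retained blue arc from cell $b$ of $J$ to cell $b'$ of $J'$. They give an edge between $(I,J,b-a)$ and $(I',J',b'-a')$, with {\em labels} $a$ and $a'$ at its endpoints. The graph $\Pi$ is simple. It has at most $m^2\rho$ vertices and $\Omega(k^{1.98})$ edges. At most $\de^2$ edges have a given label at a given vertex.

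Select each vertex independently with probability $p=1/(24\de^2)$. Call an edge {\em good} if the following conditions hold:
\begin{itemize}
\item both its endpoints are selected;
\item at neither endpoint is there another edge, leading to a selected vertex, whose label there differs from its own by $0$ or $\pm1$;
\item no third selected vertex shares a block with one of its endpoints.
\end{itemize}
Given the first condition, the others fail with probability at most $6\de^2p+4m\rho p\le1/2$. So the expected number of good edges is $\Omega(p^2k^{1.98})=\Omega(k^{0.3})$. The expected number of selected vertices is at most $pm^2\rho=O(k^{0.29})$. By Chernoff's bound, a constant multiple of $k^{0.29}$ is exceeded with probability less than $k^{-3}$, while $\Pi$ has only $O(k^2)$ edges. So we can fix an outcome with $\Omega(k^{0.3})$ good edges, incident with $r=O(k^{0.29})$ vertices. These vertices involve pairwise different blocks. Hence different good edges involve different arcs.

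For each of these vertices $(I,J,d)$, fetch $I$ and $J$. Slide the two fetched stretches through each other so that their first live ends are adjacent, and so are their last live ends. Join the point just before the first two to the point just after the last two. This splits off a circle which carries the live ends of $I$ and $J$, and otherwise only ends from $I$ and $J$ and new ends. Separate by colour the new ends left at the junction.

Only $\tO(r)$ arcs have died, so $\Omega(k^{0.3})$ good edges still have both their arcs live. On each of the $r$ circles, the red and blue ends of these edges have the same cyclic order, because their cell numbers are distinct and differ by the constant $d$. So both colours define the same ribbon graph with these circles as vertices. It is simple, and by \eqref{eq:euler} its genus is $\Omega(k^{0.3})$.

Pass to a spanning subgraph of the same genus whose components have one boundary circle each. Let $M$ be its number of edges, so that $M=\Omega(k^{0.3})$ and $M\le r\rho$. One slide on each circle brings together all the corresponding ends. Match these $M$ pairs of arcs. The $r$ circles are replaced by at most $r$ circles.

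It remains to return these circles to the junction. The matched ends divided the old circles into at most $2M+r$ {\em segments}, and the new circles are made of these segments. By the condition on labels, each segment contains the live ends of a whole red cell and of a whole blue cell. Since $\de$ is much larger than the number of deaths, it keeps live ends of both colours throughout the round. So a slide inside the segment provides a point which can be used for joining.

If a circle has more than $10\rho$ segments, choose an even number $2n$ of them, about $2\rho$ apart. For $i=1,\dots,n$, join the $i$th chosen segment to the $(2n+1-i)$th. We get $O(r+M/\rho)=O(r)$ circles. Each is made of $O(\rho)$ segments or parts of segments, together with new ends, and contains a whole segment. For each circle in turn, clean, join the circle to the junction, and separate its ends and the new ends by colour.

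The round used $O(r)=O(Mk^{-0.01})$ cuts, so \eqref{eq:round} holds. The red ends involved in working slides have total potential $O(r\De_0\Phi/k)$. Each of them passes only new ends and ends of $O(\rho)$ light blue blocks, $O(1)$ times each. So $\ell'=O(\rho\De_0/k)$. Since $\rho\De_0^2/k^2=O(k^{-1.07})$, we get \eqref{eq:load}.

{\em Calculation of the bound.}

We have $\mu k^{-0.4}\le1$. So by \eqref{eq:load}, a round multiplies $\Phi$ by at most $1+O(\mu Mk^{-1.02})$, apart from adding $1$ for each new end. There are $O(g)$ ends in all. A round lowers both genera by at least $M/2$, so it lowers $k$ by at least $M/4$. Hence the sum of $Mk^{-1.02}$ over all rounds is $O(\sum_{i\ge1}i^{-1.02})=O(1)$. At the end,
$$
 \mu\ell(e)\le\log\Phi=O(\la+\mu)
$$
for every red end $e$. Thus $\ell(e)=O(1)$. The other slides are cheap, and all ends of the blue window weigh at most $10W'$ together. This proves the proposition.
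\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:arcs}]
Start with a pair as in Proposition \ref{prop:reduction}. Apply Proposition \ref{prop:structure} to both colours, and choose the base point outside all windows. We verify \eqref{eq:goal}. All our transformations keep the systems filling. If at any time in Steps 1 and 2 the main windows of one colour have total genus at most $g\la^{-4}$, we go directly to Step 3.

{\em Step\/} 1: Eliminating small windows.

The free blue arcs have rank at least $2g\la^{-4}-O(g\la^{-5})$, which exceeds $32g^{5/6}$. A small window has genus at most $g^{1/6}$. Take the small red windows from left to right. Slide all blue ends into the current one, and apply Proposition \ref{prop:small} to the free blue arcs.

A linked pair of free arcs lies in one window, so the blue windows remain windows. A red end passes a blue end $O(1)$ times while its own window is treated, and $O(1)$ times in the slides between windows. So this process is cheap. Then treat the small blue windows in the same way, using the free arcs of the large red windows.

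{\em Step\/} 2: Eliminating large windows.

Go through the large windows of each colour from left to right, passing to the next one when the current one is exhausted. Slide the two current windows onto the same interval and apply Proposition \ref{prop:large}. Keep earlier ends to the left of this interval and later ends to its right, with the colours separated in a fixed order.

Each end becomes current once and ceases to be current once, so these slides are cheap. Any two windows meet at most once. By Proposition \ref{prop:large}, each red end passes a total weight $O(\sum W')=O(W)$. We stop when all large windows of one colour are exhausted.

{\em Step\/} 3: Absorbing the remaining genus.

The two surfaces have the same genus $h+g'$, and each still has its $h$ reserve windows. For one colour the main windows have total genus $O(g\la^{-4})$. So $g'=O(g\la^{-4})$, and in particular $g'\le h$.

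The red reserve windows provide a row of length $h$. As long as the blue genus exceeds $h$, there is a linked blue pair outside the blue reserve windows. By Lemma \ref{lm:row} we can cheaply match $g'$ pairs of the red row with such pairs. Now both surfaces have genus $h$. The blue reserve windows provide a row of length $h$, and a second application of Lemma \ref{lm:row} reduces the pair to a pair of discs.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:negami}]
Move the graphs slightly so that the vertices of each avoid the other. Remove small discs around all vertices of both graphs. Apply Theorem \ref{thm:arcs} with unit weights, and extend $f$ over the discs by the identity.
\end{proof}

\section{Bounding solutions and parametric solutions}\label{sec:solutions}

Take a polygon whose sides are labelled by the letters of $Q$, and glue together the two sides of each variable. We get a compact connected surface $S_Q$. Its boundary, which may be empty, consists of $c(Q)$ coefficient edges.

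A {\em picture} is a finite family of disjoint arcs and closed curves on $S_Q$, transversely oriented and labelled by letters of $A\cup T$. They avoid the vertices and are transverse to the edges. We require that each coefficient edge contains exactly one end, and that the letter read there is the label of the edge.

Let $x^\eta$ be the word read from a picture along the edge $x$. Then $Q^\eta=1$, because the curves pair off the letters around the polygon by disjoint chords. Conversely, every parametric solution comes from a picture: substitute it into $Q$, join cancelling letters by disjoint chords of the polygon, and glue. The $c(Q)/2$ arcs of a picture have labels in $A$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $c(Q)=0$, take the trivial solution. Otherwise take a picture of some solution and discard its closed curves. Remove small discs or half-discs around the vertices of $S_Q$. The variable edges become disjoint proper arcs, which we colour red. Colour the arcs of the picture blue and give them weight $1$.

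Let $f$ be given by Theorem \ref{thm:arcs}, and extend it to $S_Q$ by the identity. Since $f$ fixes the boundary, the image of the blue arcs under $f^{-1}$ is again a picture. It defines a solution $\al$ with $|x^\al|\le Cc(Q)/2$ for every variable $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:param}]
We may assume $n(Q)\ge1$. Take a picture of the given parametric solution $\theta$. Remove small discs or half-discs around the vertices, and one more disc $D$ inside the polygon, all disjoint from the picture. Cutting the resulting surface $S$ along the variable edges gives an annulus, so $\chi(S)=-n(Q)$.

Closed curves which bound discs in $S$ can be discarded without changing $\theta$. The other closed curves are disjoint and two-sided, so they fall into $O(n(Q))$ isotopy classes in $S$. The curves of one class lie side by side in an annulus containing no other part of the picture. Replace each class by one curve with its own parameter as a label. The new picture defines a parametric solution $\eta_0$. We have $\theta=\eta_0\om$, where $\om$ sends each of these parameters to the word read across the corresponding annulus.

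Remove a small disc centred on each closed curve, away from the variable edges. The picture becomes a family of $O(c(Q)+n(Q))$ arcs. Apply Theorem \ref{thm:arcs} as before, and extend $f$ by the identity. Then $f$ fixes $D$, all vertices and all coefficient edges.

The fundamental groupoid of $S_Q\setminus D$, based at the vertices, is free on the edges. The map $f$ acts on it by an automorphism. Replacing edges by their labels, we get an automorphism $\phi$ of $F_{A\cup\Var(Q)}$ which fixes $A$; its inverse is induced by $f^{-1}$. Since $f$ fixes the loop $\bd D$, the word $Q^\phi$ is conjugate to $Q$. So $\phi\in\Stab(Q)$.

Put $\eta=\phi\eta_0$. Then $x^\eta$ is read from the picture along $f(x)$, and therefore has length $O(c(Q)+n(Q))$. Finally $\theta=\phi^{-1}\eta\om$, so $\eta$ is a generalization of $\theta$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AHK} S. Arora, E. Hazan and S. Kale, {\em The multiplicative weights update method: a meta-algorithm and applications}, Theory Comput. 8 (2012), 121--164.

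\bibitem{CE} L. P. Comerford and C. C. Edmunds, {\em Quadratic equations over free groups and free products}, J. Algebra 68 (1981), 276--297.

\bibitem{Culler} M. Culler, {\em Using surfaces to solve equations in free groups}, Topology 20 (1981), 133--145.

\bibitem{ES} P. Erd\H os and G. Szekeres, {\em A combinatorial problem in geometry}, Compositio Math. 2 (1935), 463--470.

\bibitem{FHM} N. Fuladi, A. Hubard and A. de Mesmay, {\em Short topological decompositions of non-orientable surfaces}, arXiv:2203.06659.

\bibitem{HKMT} A. Hubard, V. Kalu\v za, A. de Mesmay and M. Tancer, {\em Shortest path embeddings of graphs on surfaces}, arXiv:1602.06778.

\bibitem{KVV} R. Kannan, S. Vempala and A. Vetta, {\em On clusterings: good, bad and spectral}, J. ACM 51 (2004), 497--515.

\bibitem{Karger} D. R. Karger, {\em Random sampling in cut, flow, and network design problems}, Math. Oper. Res. 24 (1999), 383--413.

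\bibitem{KLMT} O. Kharlampovich, I. G. Lysenok, A. G. Myasnikov and N. W. M. Touikan, {\em Quadratic equations over free groups are NP-complete}, arXiv:0802.3839.

\bibitem{KV} O. Kharlampovich and A. Vdovina, {\em Linear estimates for solutions of quadratic equations in free groups}, arXiv:1107.2843.

\bibitem{LPVV} F. Lazarus, M. Pocchiola, G. Vegter and A. Verroust, {\em Computing a canonical polygonal schema of an orientable triangulated surface}, Proc. 17th Symposium on Computational Geometry (2001), 80--89.

\bibitem{LM} I. Lysenok and A. Myasnikov, {\em A polynomial bound on solutions of quadratic equations in free groups}, arXiv:1107.1707.

\bibitem{MSTW} J. Matou\v sek, E. Sedgwick, M. Tancer and U. Wagner, {\em Untangling two systems of noncrossing curves}, arXiv:1302.6475.

\bibitem{Negami} S. Negami, {\em Crossing numbers of graph embedding pairs on closed surfaces}, J. Graph Theory 36 (2001), 8--23.

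\bibitem{Ol} A. Yu. Ol'shanskii, {\em Diagrams of homomorphisms of surface groups}, Sibirsk. Mat. Zh. 30 (1989), 150--171.

\bibitem{SW} T. Saranurak and D. Wang, {\em Expander decomposition and pruning: faster, stronger, and simpler}, arXiv:1812.08958.

\bibitem{SA} M. Sharir and P. K. Agarwal, {\em Davenport--Schinzel sequences and their geometric applications}, Cambridge University Press, 1995.

\bibitem{Univ} {\em Universal families of curves and shortest path embeddings on surfaces}, preprint, arXiv:2612.16880.

\end{thebibliography}

\end{document}
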